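\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathcal K}
\newcommand{\X}{\mathcal X}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\trdeg}{tr.deg}
\title{A classification of minimal differential equations of arbitrary order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that a minimal algebraic differential equation of any order over $\C(t)^{\rm alg}$ has a finite quotient with the Painlev\'e property, a finite quotient with a natural boundary of positive length, or a finite quotient whose generic solutions are pairwise algebraically independent. Thus Lascar's $\omega$-categoricity conjecture can fail over this field only for equations of the first two kinds. In order one the result recovers Hrushovski's finiteness theorem for the equations of general type of Kumbhakar, Roy and Srinivasan.
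\end{abstract}
\maketitle

\section{Introduction}

Let $k$ be an algebraic closure of $\C(t)$, with the derivation $\delta=d/dt$. An \emph{equation of order $n\ge1$} is a differential field $K$, finitely generated and of transcendence degree $n$ over $k$. The basic example is the function field of an irreducible equation $f(t,y,\dots,y^{(n)})=0$. A \emph{generic solution} is a differential $k$-embedding of $K$ in a differential field; we identify it with the image $y$ of a tuple of generators. A \emph{companion} is a differential $k$-embedding $K\to K^{\rm alg}$. It amounts to a generic solution algebraic over a given one. A \emph{finite quotient} of $K$ is a differential subfield $K_0\supseteq k$ with $[K:K_0]<\infty$.

The equation is \emph{minimal} if $\trdeg(F\langle y\rangle|F)\in\{0,n\}$ for every generic solution $y$ and every differential field $F\supseteq k$. All first order equations are minimal, and so are the generic types of strongly minimal sets. Minimality passes to finite quotients. It is also unaffected when $k$ is replaced by a smaller algebraically closed field of definition.

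Every equation has a \emph{model}. This consists of a smooth connected curve $T$, finite and \'etale over the complement of a finite set $\Sigma\subset\C$, a closed subvariety $\X\subset T\times\C^N$ smooth over $T$ with irreducible fibres $X_t$, and a polynomial system $y'=P(t,y)$ on $\X$. The words \emph{almost all solutions} refer to Lebesgue measure on initial values. A point $\tau\in\C$ is an \emph{exposed singularity} of a solution if some branch of the solution is meromorphic on an open disc having $\tau$ on its boundary, and does not extend meromorphically across $\tau$. \emph{Length} means one-dimensional Hausdorff measure. We distinguish three types of equations.

\begin{enumerate}[(I)]
\item (\emph{Painlev\'e type}) Some finite quotient has the Painlev\'e property: in a suitable model, every solution continues meromorphically along every path in $T$.
\item (\emph{boundary type}) Some finite quotient has a natural boundary of positive length: for a non-null set of its solutions, the set of exposed singularities has positive length.
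\item (\emph{rigid type}) Some finite quotient has the property that any two distinct generic solutions $y,z$ are independent, that is, $\trdeg(k\langle y,z\rangle|k)=2n$.
\end{enumerate}

\begin{theorem}\label{main}
Every minimal equation, of any order, is of Painlev\'e, boundary or rigid type. In particular, a minimal equation with infinitely many companions is of Painlev\'e or boundary type.
\end{theorem}

The types need not be exclusive. Neither (I) nor (II) can be omitted. The Manin kernel of a non-isotrivial elliptic curve is minimal \cite{HS94}, has the Painlev\'e property, and has infinitely many companions, given by multiplication by integers. The equation of the modular function $j$ is minimal and has infinitely many companions, given by Hecke correspondences \cite{FS18}. Its solutions have circles as natural boundaries. The theorem says that any minimal equation with infinitely many companions must share one of these two analytic features.

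Here is a form of the result whose hypotheses do not mention quotients. For a solution $y$, let $\operatorname{Sing}(y)$ be the set of end points $\tau\in\C$ of polygonal paths such that $y$ continues meromorphically along the path before its end, but is not given by a convergent Puiseux series at $\tau$.

\begin{corollary}\label{sing}
Let $K$ be minimal, and suppose that $\operatorname{Sing}(y)$ has length zero for almost all solutions $y$. Then $K$ is of Painlev\'e or rigid type. If, moreover, no finite set contains $\operatorname{Sing}(y)$ for almost all $y$, then $K$ is of rigid type.
\end{corollary}

For instance, a minimal equation whose singularities are countable, and whose solutions have movable logarithmic branch points, has only finitely many companions.

\subsection{First order equations \cite{KRS24}, \cite{NvT22}}
Kumbhakar, Roy and Srinivasan \cite{KRS24}, extending work of Noordman, van der Put and Top \cite{NvT22}, divide first order equations into algebraic, Riccati, Weierstrass and general type. Their conjecture on the number of independent solutions was proved in \cite{KS25} and \cite{FLLN26}. For $n=1$, Painlev\'e's theorem that movable singularities are algebraic rules out (II). By the theorems of Fuchs and Poincar\'e (see \cite{Mv07}), type (I) consists of the equations of algebraic, Riccati and Weierstrass type. So Theorem \ref{main} says that first order equations of general type are rigid. This is a theorem of Hrushovski \cite{Hru95}; see also \cite{FM17}. His proof rests on Jouanolou's theorem on invariant hypersurfaces. That method does not reach higher order, because the graph of a companion has codimension $n$.

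\subsection{Lascar's conjecture \cite{FS18}, \cite{CFN20}}
A minimal equation is \emph{geometrically trivial} if pairwise independent generic solutions are always jointly independent. The minimal equations that are not geometrically trivial were classified by Hrushovski and Sokolovi\'c \cite{HS94}. Lascar conjectured that the trivial ones are $\omega$-categorical; for a generic type, this amounts to having finitely many companions. Freitag and Scanlon \cite{FS18} disproved this with the $j$-function, and Casale, Freitag and Nagloo \cite{CFN20} gave further counterexamples from arithmetic Fuchsian groups. Positive results in higher order concern particular families, such as generic Painlev\'e equations \cite{NP17} and equations of Brestovski form \cite{DN25}. The theorem of Freitag, Jaoui and Moosa \cite{FJM22} reduces joint independence to the independence of any three solutions, but does not bound the number of relations between two. Theorem \ref{main} restricts the possible counterexamples in all orders.

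\begin{corollary}\label{lascar}
Let $K$ be minimal and geometrically trivial, and of neither Painlev\'e nor boundary type. Then $K$ has a finite quotient $K_1$ such that any $m$ distinct generic solutions of $K_1$ generate a differential field of transcendence degree $mn$ over $k$. In particular, the generic type of $K$ is $\omega$-categorical.
\end{corollary}

Geometric triviality is automatic for minimal autonomous equations of order greater than one \cite[Proposition 5.8]{CFN20}. We do not determine which equations of types (I) and (II) have infinitely many companions.

\subsection*{Organisation of the paper}
Section \ref{prelim} collects analytic tools and Section \ref{outline} outlines the proof. Sections \ref{transverse} and \ref{quotient} are algebraic, and construct a finite quotient on which companions do not ramify along solutions. Section \ref{radius} studies radii of meromorphy. Theorem \ref{main} is proved in Section \ref{rank} and its corollaries in Section \ref{applications}.

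\section{Analytic preliminaries}\label{prelim}

We abbreviate plurisubharmonic to psh. The following results are used without proof.

\begin{enumerate}[({A}1)]
\item (Hartogs, Levi; see \cite[Chapter 1]{Siu74}) Let $\varphi$ be meromorphic near $W\times\{0\}\subset W\times\C$. Let $R(x)$ be the supremum of the $R$ such that $\varphi$ extends meromorphically to $O\times D(0,R)$ for some neighbourhood $O$ of $x$. Then $-\log R$ is psh, or identically $-\infty$.

\item (Rothstein's theorem \cite[Theorem 4.1]{JP03}, with \cite{BT82}) In (A1), suppose that no slice $\{x\}\times D$ lies in the polar set of $\varphi$. Then, outside a pluripolar set, $R(x)$ is the radius of meromorphy of $\varphi(x,\cdot)$.

\item \cite{BT82} The currents $v_0\,dd^cv_1\wedge\dots\wedge dd^cv_q$ are defined for locally bounded psh functions, and are continuous along decreasing sequences. Locally bounded families of psh functions are bounded in $W^{1,2}_{\rm loc}$.

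\item (See \cite[Section 1]{BEGZ10}) Let $X\subset\C^N$ be a smooth affine variety of dimension $n$ and $\omega$ the Fubini--Study form. If $w$ is locally bounded and psh on $X$, and $w\le A(1+\log(1+|x|))$, then $\int_X(dd^cw)^q\wedge\omega^{n-q}$ is bounded in terms of $A$, $n$ and $\deg X$.

\item (Calder\'on, Zygmund; see \cite{ABC14}) If $\Delta f$ is a measure, then $\nabla f$ is differentiable in the $L^1$ sense, hence approximately differentiable, almost everywhere. At such a point the second order blow-ups of $f$ converge to a quadratic polynomial. So the approximate Hessian is symmetric, and its Levi form is nonnegative if $f$ is psh.

\item \cite[3.1.8, 3.2.5, 3.2.11]{Fed69} An almost everywhere approximately differentiable map, such as a $W^{1,1}_{\rm loc}$ map, is Lipschitz on each of countably many compact sets whose union has full measure. The area and coarea formulas hold on this union.

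\item (Alexander \cite{Ale97}) A closed, locally integer rectifiable current of bidimension $(d,d)$ on a complex manifold is a holomorphic chain. (Bishop \cite{Bis64}) A closed pure-dimensional analytic subset of $\C^N$ of finite Fubini--Study volume is algebraic, and its degree is proportional to that volume.
\end{enumerate}

The next lemma lets us compute with pointwise products of gradients. Estimates of this kind are familiar from the work of B\l ocki \cite{Blo06}.

\begin{lemma}\label{jacobian}
Let $v=(v_0,\dots,v_l)$ be nonnegative, locally bounded psh functions on a smooth affine variety $X\subset\C^N$ of dimension $n$, and let $\Theta=dv_1\wedge\dots\wedge dv_l$, computed pointwise.
\begin{enumerate}[(i)]
\item For every smooth function $\chi$ on $\R^{l+1}$, the forms $\chi(v)\Theta$ and $(\partial_0\chi)(v)\,dv_0\wedge\Theta$ are locally integrable. The second is the exterior derivative of the first, in the sense of currents.
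\item If $v_i\le A(1+\log(1+|x|))$ for all $i$, then $\int_{\{\max v_i<M\}}|\Theta|_\omega\,\omega^n$ is bounded in terms of $A,M,l,n$ and $\deg X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Work in a chart, and let $v_i^j$ be the decreasing mollifications of $v_i$. We claim that each product $\partial v_{i_1}^j\wedge\dots\wedge\partial v^j_{i_q}$ converges in $L^2_{\rm loc}$. The difference of two terms of this sequence is a sum of products in which one factor is $\partial b$, with $b=v_i^j-v_i^{j'}$. For a nonnegative psh function $u$ we have $du\wedge d^cu\le dd^c(u^2)$. So, for a cut-off function $\xi$, the squared norm of such a product is bounded by a constant times
\[
\int\xi\,db\wedge d^cb\wedge S=\frac12\int b^2\,dd^c\xi\wedge S-\int\xi\,b\,dd^cb\wedge S,
\]
where $S$ is a product of forms $dd^c((v_{i'}^{j''})^2)$, $j''\in\{j,j'\}$, and of a power of $\omega$. Both terms tend to zero as $j,j'\to\infty$, by (A3). This proves the claim. The limit is the pointwise product, since the gradients converge almost everywhere.

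Each component of a product of the $dv_i^j$ has the form $\pm\partial v^j_I\wedge\bar\partial v^j_J$, and therefore converges in $L^1_{\rm loc}$. Passing to the limit in the formula for smooth functions gives (i).

For (ii), take $g$ smooth, convex and increasing, with $g''\ge1$ on $[0,M]$ and $g'$ bounded. Put $w=\sum g(v_i)$. Using the mollifications and (A3), we get $|\partial v_I|_\omega^2\,\omega^n\le C\,(dd^cw)^{|I|}\wedge\omega^{n-|I|}$ on the open set $\{\max v_i<M\}$. Now apply (A4) and the Cauchy--Schwarz inequality.
\end{proof}

\section{Outline of the proof of the main theorem}\label{outline}

The idea is to identify a solution by the positions of its singularities.

Step 1. A companion of $y$ is algebraic over $y$, so it has the same singularities except for algebraic branch points. We show that there are only finitely many full families of Puiseux solutions with a pole. It follows that the local monodromies which produce extra branch points generate a compact group. After dividing by this group, a solution and its companions have the same discs of meromorphy.

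Step 2. The functions $u_a=-\log(\text{radius of meromorphy at }a)$ are psh functions of the initial value, with logarithmic growth. (Plurisubharmonic variation of this kind also underlies Brunella's work \cite{Bru03} on foliations.) Let $\mu$ be the largest number of them with independent differentials on a set of positive measure. Then $0\le\mu\le2n$.

Step 3. If $\mu=0$, there are no movable singularities other than poles. If $\mu=2n$, Lemma \ref{jacobian} shows that only finitely many solutions share the same radii, so there are finitely many companions. Suppose that $0<\mu<2n$ and that there is no natural boundary of positive length. Then the level sets of the $u_a$ are closed currents of finite mass with complex tangent spaces. Hence they are algebraic. They are carried into each other by the flow, and this contradicts minimality.

\section{Transverse valuations}\label{transverse}

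Let $\K$ be a finitely generated field of transcendence degree $n+1$ over $\C$, with a $\C$-derivation $\delta$ and an element $t$ such that $\delta t=1$. A divisorial valuation $\nu$ of $\K$ is \emph{transverse} if, on a smooth model on which $\nu$ is a prime divisor, this divisor is not invariant under the foliation defined by $\delta$. Such divisors are also called dicritical. Transversality is preserved by extension and by restriction along finite field extensions.

Let $z$ be a uniformizer of a transverse valuation $\nu$. The derivation $\delta/\delta z$ preserves the valuation ring and sends $z$ to $1$. By Taylor's formula, the completion of $\K$ is $\kappa((z))$, where $\kappa$ is its field of $\delta$-constants. The field $\kappa$ is isomorphic to the residue field, so $\trdeg(\kappa|\C)=n$. Consequently, if $\nu(s)=m>0$, there is an embedding $\K\to\kappa^{\rm alg}((s^{1/m}))$ under which $\delta$ becomes a multiple of $d/ds$.

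\begin{proposition}\label{finite}
For each $s\in\K^\times$, only finitely many transverse valuations satisfy $\nu(s)>0$.
\end{proposition}

\begin{proof}
Suppose that $\nu_1,\nu_2,\dots$ are distinct such valuations. Embed $\K$ accordingly in fields $F_i((s^{1/m_i}))$, with $F_i$ algebraically closed of transcendence degree $n$ over $\C$. Let $\ord_i$ be the order in $s$. In each of these fields $\theta=(s/\delta s)\delta$ acts as $s\,d/ds$. Fix a nonprincipal ultrafilter on the indices; ``for most $i$'' means ``for all $i$ in a member of the ultrafilter''.

The Lie derivative along $\theta$ acts on $\Omega=\Omega_{\K|\C(s)}$. Differentiating the coefficients of series gives a $\theta$-equivariant map
\[
\Omega\otimes_\K F_i((s^{1/m_i}))\longrightarrow\Omega_{F_i|\C}((s^{1/m_i})).
\]
It is an isomorphism, because $n$ elements of $\K$ have algebraically independent residues.

\emph{Step 1. Suppose that, for most $i$, an element $h\in\K$ has $\ord_ih\ge0$ and constant term in $\C$. Then this constant term is the same for most $i$.}

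Suppose not. Then $h$ is not algebraic over $\C(s)$, so $dh\ne0$ in $\Omega$. Take a relation of least order
\begin{equation}\label{relation}
d(\theta^rh)+b_1\,d(\theta^{r-1}h)+\dots+b_r\,dh=0,\qquad b_j\in\K .
\end{equation}
In the $i$-th expansion, the $n$ components of $dh$ have positive order. By the Wronskian criterion they span an $F_i$-space of dimension $r$. This space has a basis with distinct orders $e_1,\dots,e_r>0$. So the operator $\theta^r+b_1\theta^{r-1}+\dots+b_r$ is a product of factors $\theta-e_j-(\text{a series of positive order})$. Hence $\ord_ib_j\ge0$ and $\ord_ib_r=0$.

Let $\mathcal O$ be the valuation ring of those $f\in\K$ with $\ord_if\ge0$ for most $i$. Choose a smooth projective model on which $s$, the $b_j$, and $h,\theta h,\dots,\theta^{r+1}h$ are morphisms to $\mathbb P^1$, and on which the divisor of $s$ has simple normal crossings. Let $Z$ be the centre of $\mathcal O$. All these functions are regular at the generic point of $Z$. On $Z$, the function $b_r$ is nonzero, the $\theta^jh$ with $j\ge1$ vanish, and $h$ is not constant.

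Take a regular system of parameters along $Z$ that includes equations of the components of the divisor of $s$ through $Z$. Complete it by functions, $h$ among them, which restrict to a transcendence basis of $\C(Z)$. In these coordinates $\partial=\partial/\partial h$ preserves the ideal of $Z$, and $\partial s/s$ is regular. The derivation $\partial-(\partial s/s)\theta$ kills $s$. Evaluating (\ref{relation}) on it and restricting to $Z$ gives $b_r|_Z=0$, a contradiction.

Apply Step 1 to $h=\theta f/f$, whose constant term is $\ord_if$. We find that \emph{for each $f\in\K^\times$, the rational number $\ord_if$ is the same for most $i$}. The same argument applies to each nonzero $\eta\in\bigwedge^n\Omega$.

\emph{Step 2. The exponents of an element $y\in\K$ do not accumulate.} (The argument is in the style of Kaplansky's treatment of pseudo-convergent sequences; compare \cite{GS91}.)

The successive exponents $\gamma_0<\gamma_1<\cdots$ in the $i$-th expansion of $y$ satisfy
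\[
\gamma_j=\ord_i(\theta-\gamma_0)\cdots(\theta-\gamma_{j-1})y.
\]
So each $\gamma_j$ is the same for most $i$. Suppose that this sequence is infinite. We prove that $\gamma_j\to\infty$.

Work in the ultraproduct of the series fields. It contains $\K$ and $F[s^\Q]$, where $F$ is the ultraproduct of the $F_i$. Let $c_j\in F^\times$ be the coefficient of $s^{\gamma_j}$ in $y$, and put $y_j=\sum_{l<j}c_ls^{\gamma_l}$. For $Q\in F[s^\Q][Y_0,\dots,Y_n]$ write $Q(z)=Q(z,\theta z,\dots,\theta^nz)$. Call $Q$ \emph{stable} if, for large $j$, the value $Q(y_j)$ is nonzero and its leading term does not depend on $j$.

Let $Q$ be nonconstant, and suppose that all its nonzero partial derivatives of positive order are stable. Let $\beta$ be the least of the eventual orders of the $(\partial Q/\partial Y_l)(y_j)$. We claim that there is a nonzero $\lambda\in F[X]$ such that, for large $j$ and for $z=y_{j+1}$ or $z=y$,
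\begin{equation}\label{taylor}
Q(z)-Q(y_j)=\lambda(\gamma_j)\,c_j\,s^{\beta+\gamma_j}+\text{terms of higher order}.
\end{equation}
Note that $\lambda(\gamma_j)\ne0$ for large $j$. So if $Q$ is itself stable, the claim with $z=y_{j+1}$ gives
\begin{equation}\label{stable}
\beta+\gamma_j>\ord Q(y_j)\quad\text{for large }j .
\end{equation}
We prove the claim by induction on $\deg Q$. The linear part of the Taylor expansion at $y_j$ has the form (\ref{taylor}). Applying (\ref{stable}) to the derivatives of $Q$ gives $\ord\partial^\alpha Q(y_j)+(|\alpha|-1)\gamma_j>\beta$ for $|\alpha|\ge2$. So the other Taylor terms have higher order, and the claim follows.

There is a nonzero $Q_0\in\C[s][Y_0,\dots,Y_n]$ with $Q_0(y)=0$. If $Q_0$ and all its nonzero derivatives were stable, (\ref{taylor}) and (\ref{stable}) would give $Q_0(y)\ne0$. Hence some nonzero derivative $Q$ of $Q_0$, possibly $Q_0$ itself, is unstable while all its own nonzero derivatives are stable. Such a $Q$ is nonconstant. If $\ord Q(y_j)\ne\beta+\gamma_j$ for some large $j$, then (\ref{taylor}) shows that the leading term is constant from $j+1$ onwards, and $Q$ is stable. Therefore $\gamma_j=\ord Q(y_j)-\beta$ for all large $j$. Since $Q$ has coefficients in $\C[s]$, this puts $\gamma_j$ in the group generated by $1,\gamma_0,\dots,\gamma_{j-1}$. All the $\gamma_j$ thus lie in a finitely generated, hence discrete, subgroup of $\Q$.

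\emph{Step 3.} Choose $f_1,\dots,f_n\in\K$ with $\eta=df_1\wedge\dots\wedge df_n\ne0$ in $\bigwedge^n\Omega$. The order of $\eta$ is the same for most $i$. By Step 2, its leading coefficient involves only a fixed finite set of coefficients of the $f_l$. So some $n$ of these coefficients, the same ones for most $i$, are algebraically independent over $\C$.

If $c$ is the coefficient of $s^{\gamma_j}$ in $y$, and $\gamma_j=p/q$, then the element
\[
s^{-p}\big((\theta-\gamma_0)\cdots(\theta-\gamma_{j-1})y\big)^q\in\K
\]
has as its residue a nonzero rational multiple of $c^q$. We therefore obtain $g_1,\dots,g_n\in\K$ whose residues are algebraically independent for most $i$. For these $i$, the valuation $\ord_i$ restricts to the $s$-adic valuation of $\C(g_1,\dots,g_n)(s)$. The field $\K$ is finite over this field, so that valuation has only finitely many extensions to $\K$. This is a contradiction.
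\end{proof}

From now on we consider only transverse valuations with $\nu(t)\ge0$. Let $\tau\in\kappa$ be the constant term of $t$. Put $\xi=t-\tau$, and call $m(\nu)=\nu(\xi)$ the \emph{branching index} of $\nu$. Then $\K$ embeds in $\kappa^{\rm alg}((\xi^{1/m(\nu)}))$, with $\delta=d/d\xi$. Geometrically, $m(\nu)$ is the ramification index of $t$ on the leaf through a general point of the divisor.

\begin{corollary}\label{branch}
Only finitely many transverse valuations have $m(\nu)>1$.
\end{corollary}

\begin{proof}
Let $A\ni t$ be a finitely generated, $\delta$-stable $\C$-algebra with fraction field $\K$. If $\nu\ge0$ on $A$, then all derivatives of elements of $A$ have nonnegative order in $\xi$. So no fractional exponent occurs, and $m(\nu)=1$. Otherwise $\nu(1/a)>0$ for one of the finitely many generators $a$ of $A$, and Proposition \ref{finite} applies.
\end{proof}

\section{A finite quotient without removable branching}\label{quotient}

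Write $K=k\K$ with $\K$ as in Section \ref{transverse}, and put $L=K^{\rm alg}$. Let $\mathcal G$ be the group of differential automorphisms of $L$ over $\C(t)$, with the topology of pointwise convergence. The subgroup $\mathcal U=\operatorname{Gal}(L|\K)$ is compact and open. Every companion extends to an element of $\mathcal G$.

\begin{proposition}\label{reduced}
There is a differential subfield $\K_0\supseteq\C(t)$ of finite index in $\K$ with the following property. If $\nu$ is a transverse valuation of $\K_0$ with $m(\nu)=1$, then $\nu$ is unramified in every finite compositum $\K_0\cdot g_1\K_0\cdots g_l\K_0$, where $g_j\in\mathcal G$.
\end{proposition}

\begin{proof}
Let $w$ be an extension to $L$ of a transverse valuation of $\K$. The group $\mathcal G$ permutes these $w$. Each gives a differential embedding $\iota$ of $L$ in the Puiseux field $\bigcup_m\kappa^{\rm alg}((\xi^{1/m}))$, unique up to the choice of roots of $\xi$. Let $\sigma$ be the automorphism $\xi^{1/m}\mapsto e^{2\pi i/m}\xi^{1/m}$. It commutes with $\delta$ and fixes $t$. When $\sigma\iota(L)=\iota(L)$, put $\sigma_w=\iota^{-1}\sigma\iota\in\mathcal G$. This element depends only on $w$, and $\sigma_{gw}=g\sigma_wg^{-1}$. So the set $S$ of all integer powers of all the $\sigma_w$ is closed under conjugation.

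Let $\nu=w|_\K$. Then $\sigma_w^{m(\nu)}\in\mathcal U$, and all extensions of $\nu$ to $L$ are conjugate under $\mathcal U$. By Corollary \ref{branch}, $S$ lies in finitely many double cosets of $\mathcal U$, so $\overline S$ is compact. There is also an integer $M$ with $a^M\in\mathcal U$ for all $a\in\overline S$.

Let $\mathcal N$ be the normal subgroup generated by $S$. We show that $[\mathcal N\mathcal U:\mathcal U]$ is finite, by the argument of Dietzmann and U\v sakov \cite{Usa63}. Cover $\overline S$ by open sets $W_1,\dots,W_c$ such that any product of $M$ elements of one $W_i$ lies in $\mathcal U$. A word in $S$ of length greater than $c(M-1)$ has $M$ letters in the same $W_i$. Move these letters to the right end, using $ab=(aba^{-1})a$, and delete them. The result is a shorter word in $S$ with the same coset modulo $\mathcal U$. So every coset in $\mathcal N\mathcal U$ is represented by a word of bounded length. By compactness there are finitely many cosets.

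Let $\K_0$ be the fixed field of $\mathcal N\mathcal U$. It has finite index in $\K$. Since $\mathcal N$ is normal, it fixes every $g\K_0$. Now let $\nu$ be a transverse valuation of $\K_0$ with $m(\nu)=1$, and let $w$ be any extension to $L$. Then $\sigma$ fixes $\iota(\K_0)$, so it preserves the algebraic closure $\iota(L)$ of $\iota(\K_0)$. Thus $\sigma_w$ is defined and lies in $\mathcal N$. Hence $\iota(g\K_0)\subset\kappa^{\rm alg}((\xi))$ for all $g\in\mathcal G$, which proves the proposition.
\end{proof}

Put $K_0=k\K_0$. For the rest of the proof, fix a model $\X\to T$ of $K_0$ with function field $\K_0$. We identify discs in $\C\setminus\Sigma$ with their lifts to $T$. For $x\in X_t$, let $\varphi(x,\zeta)$ be the value at time $\zeta$ of the solution with initial value $x$.

A companion $g$ of $K_0$ defines a correspondence of $\X$ with itself over $T$, commuting with the flow. Let $\X^\circ\subset\X$ be a Zariski open set over which the Galois closure $\K'$ of $\K_0\cdot g\K_0$ is \'etale, and over which all branches of the correspondence are local biholomorphisms.

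\begin{lemma}\label{continuation}
Let $x\in X_t\cap\X^\circ$, and let $x'\in X_t$ correspond to $x$. Let $\Delta\subset T$ be a simply connected domain containing $t$. If $\varphi$ extends meromorphically to $O\times\Delta$ for a neighbourhood $O$ of $x$, then the same is true for $x'$.
\end{lemma}

\begin{proof}
We may take $O$ to be a ball in $X_t\cap\X^\circ$. The flow is a meromorphic map $\Phi\colon O\times\Delta\dashrightarrow\X$ whose Jacobian is not identically zero. Pulling back $\K'$ gives a finite normal cover $Y\to O\times\Delta$, unbranched over $O\times\{t\}$, on which the elements of $\K'$ are meromorphic functions.

Suppose that $\Gamma$ is a component of the branch divisor. It does not meet $O\times\{t\}$. Hence it is transverse to the discs $\{x_1\}\times\Delta$ at its general point. Its image in a smooth projective model of $\K_0$ is not Zariski dense, since $\K'$ is generically \'etale. If the Zariski closure of the image has codimension at least two, blow it up near its generic point. This lowers the order of vanishing of the Jacobian of $\Phi$ along $\Gamma$. After finitely many such steps, the closure is a prime divisor $E$.

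The leaves $\Phi(x_1,\cdot)$ cross $E$ at a Zariski dense set of points, so $E$ is transverse. They are parametrized by the function $t$ itself, so $m(E)=1$. The field $\K'$ is a compositum of images of $\K_0$ under $\mathcal G$. By Proposition \ref{reduced}, it is \'etale over the generic point of $E$. So $Y$ is unbranched at a general point of $\Gamma$, a contradiction.

By purity of the branch locus and simple connectedness, $Y$ is a trivial cover. The functions in $g\K_0$, restricted to the appropriate sheet, give the required extension.
\end{proof}

\section{The radius of meromorphy}\label{radius}

Put $d(a)=\min(1,\operatorname{dist}(a,\Sigma))$. For $x\in X_t$, let $\rho(x)$ be the supremum of the $R\le d(t)$ such that $\varphi$ extends meromorphically to $O\times D(t,R)$ for some neighbourhood $O$ of $x$. For $|a-t|<\rho(x)$, define $\rho_a(x)\le d(a)$ in the same way, using discs centred at $a$ and the branch of $\varphi$ defined on $D(t,\rho(x))$. Thus $\rho_t=\rho$. Set
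\[
u=-\log\rho,\qquad u_a=-\log\rho_a .
\]
These functions have the following properties.

\begin{enumerate}[(R1)]
\item $u$ is psh on $X_t$, and $u_a(x)$ is psh in $(x,a)$ on the open set $\{|a-t|<\rho(x)\}$. This follows from (A1), since $-\log d$ is subharmonic.
\item $\rho_a(x)$ is $1$-Lipschitz in $a$. In particular $0\le u_a\le-\log(\rho-|a-t|)$.
\item $u(x)\le A(1+\log(1+|x|))$, with $A$ locally uniform in $t$. This is Cauchy's existence theorem for a polynomial system.
\item $u_a$ is preserved by the local flow, as long as $a$ stays in the disc of meromorphy.
\item For each companion, $u$ and all the $u_a$ agree at corresponding points outside a proper Zariski closed subset of $\X$. To see this, apply Lemma \ref{continuation} in both directions, with $\Delta$ a disc or a union of two overlapping discs.
\end{enumerate}

For almost every $x\in X_t$, define a subspace of the real cotangent space of $X_t$ by
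\[
V(x)=\operatorname{span}_\R\{du_a(x): a\in\Q(i),\ |a-t|<\rho(x)\}.
\]
If $a'\to a$, then $u_{a'}\to u_a$ locally uniformly, by (R2). By (A3), $du_{a'}\to du_a$ weakly in $L^2_{\rm loc}$. The $L^2$ forms with values in $V$ make up a closed subspace. Hence, \emph{for every fixed $a$, we have $du_a\in V$ almost everywhere on the domain of $u_a$.}

\begin{proposition}\label{complex}
If $K_0$ has no natural boundary of positive length, then for every $t$ and almost every $x\in X_t$ the space $V(x)$ is stable under the complex structure.
\end{proposition}

\begin{proof}
Put $f(x,a)=u_a(x)$ and $g=\partial f/\partial a$. We show that $d^c_xf(x,a)\in V(x)$ for almost all $(x,a)$. The weak limit argument above then gives $d^cu_a\in V$ almost everywhere for every $a$, which is the assertion.

On the set where $\rho_a(x)=d(a)$, we have $d_xf=0$ almost everywhere. So we work on the set $B$ where $\rho_a(x)<d(a)$.

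Apply (A2) for rational $a$, and use (R2). For almost every $x$ and all $a$ with $(x,a)\in B$, the number $\rho_a(x)$ is the radius of meromorphy at $a$ of the single solution $\varphi(x,\cdot)$. So this solution has an exposed singularity $\tau$ with $|\tau-a|=\rho_a(x)$. For $a'$ near $a$ we have $\rho_{a'}(x)\le|\tau-a'|$, with equality at $a'=a$. Wherever the Lipschitz function $f(x,\cdot)$ is differentiable, we therefore have
\begin{equation}\label{eikonal}
g=\frac1{2(\tau-a)},\qquad f=\log|2g| .
\end{equation}
In particular $\tau=\tau(x,a)$ is determined almost everywhere on $B$.

All derivatives in the rest of the proof are approximate derivatives. They exist almost everywhere, by (A5). For almost every $x$, the map $a\mapsto\tau(x,a)$ takes its values in a set of length zero. By (A6) and the area formula on lines, its derivative vanishes almost everywhere. Then (\ref{eikonal}) gives $\partial^2f/\partial a\,\partial\bar a=0$ almost everywhere on $B$.

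The Levi form of $f$ is nonnegative and has a zero on its diagonal. So the entries in that row vanish, which means that $\bar\partial_xg=0$. Differentiating $f=\log|2g|$ now gives
\[
\partial_xf=\frac{\partial_xg}{2g}=\frac{d_xg}{2g}.
\]
Finally, $d_xf(x,a)\in V(x)$ for almost every $a$, and $V(x)$ does not depend on $a$. By symmetry of the Hessian, $d_xg=\partial_a(d_xf)$ lies in $V(x)\otimes\C$. Hence $\partial_xf\in V(x)\otimes\C$, and so $d_x^cf\in V(x)$.
\end{proof}

\section{Level sets of the radii}\label{rank}

Let $\mu$ be the largest integer such that $\dim V(x)=\mu$ on a set of positive measure in some fibre $X_t$.

\begin{proposition}\label{zero}
If $\mu=0$, then $K_0$ has the Painlev\'e property.
\end{proposition}

\begin{proof}
On each fibre $du=0$ almost everywhere. Since $u$ is psh and $X_t$ is connected, $\rho$ equals a constant $r(t)$ on $X_t$. Evaluating (R3) along a local section of $\X\to T$ shows that $r$ is locally bounded below by a positive number. A solution which is holomorphic at $t$ is meromorphic on $D(t,r(t))$. Its poles are isolated, so it can be continued along any path in steps of fixed size.
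\end{proof}

Now suppose that $\mu>0$. We can choose $t_0$, points $a_1,\dots,a_\mu$, and $R,\varepsilon>0$ with $\max|a_j-t_0|+4\varepsilon<R<1$, such that
\[
U=(u_{a_1},\dots,u_{a_\mu})
\]
has rank $\mu$ on a subset of positive measure of $\{x\in X_{t_0}:\rho(x)>R\}$. Put $a_0=t_0$. For $|t-t_0|<\varepsilon$, define open sets
\[
\Omega_t=\{x\in X_t:\rho(x)>R-2\varepsilon\},\qquad E_t=\{x\in\Omega_t:\rho_{a_0}(x)>R\}.
\]
On $\Omega_t$ all the $u_{a_j}$ are defined and at most $-\log\varepsilon$. On $E_t$ we have $\rho>R-\varepsilon$. Put $\Theta_t=du_{a_1}\wedge\dots\wedge du_{a_\mu}$ on $E_t$, and $\Theta_t=0$ on $X_t\setminus E_t$.

\begin{lemma}\label{closed}
The integral $\int_{X_t}|\Theta_t|_\omega\,\omega^n$ is bounded independently of $t$. For every $\chi\in C_c^\infty(\R^\mu)$, the current $\chi(U)\Theta_t$ is closed on $X_t$.
\end{lemma}

\begin{proof}
Let $\psi=C(u+\log(R-\varepsilon))$, with $C$ so large that $\psi\ge-\log\varepsilon$ outside $\Omega_t$. For $0\le j\le\mu$, put $v_j=\max(u_{a_j},\psi)$ on $\Omega_t$ and $v_j=\psi$ elsewhere. By the gluing lemma for psh functions, $v_j$ is psh on $X_t$. It is nonnegative, and has logarithmic growth uniformly in $t$, by (R3). Since $\psi<0$ on $E_t$, we have $v_j=u_{a_j}$ there. Also $E_t=\{v_0<-\log R\}$. The first assertion now follows from Lemma \ref{jacobian}(ii).

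Let $h$ be a smooth function with support in $(-\infty,-\log R)$. By Lemma \ref{jacobian}(i),
\[
d\big(h(v_0)\chi(U)\Theta_t\big)=h'(v_0)\,\chi(U)\,du_{a_0}\wedge\Theta_t .
\]
The right side vanishes almost everywhere, because its $\mu+1$ factors lie in $V$ and $\dim V\le\mu$. Let $h$ increase to the indicator function of $(-\infty,-\log R)$, and use dominated convergence.
\end{proof}

Let $G_t\subset E_t$ be a set of full measure for $U$ as in (A6). Let $G_t'\subset G_t$ be the set on which $U$ has rank $\mu$.

\begin{proposition}\label{full}
If $\mu=2n$, then $K_0$ has finitely many companions.
\end{proposition}

\begin{proof}
Suppose that there is an infinite sequence of distinct companions. For all $t$ outside a countable set, they associate infinitely many distinct points of $X_t$ to almost every $x\in X_t$, through local biholomorphisms that satisfy (R5). Choose such a $t$ close to $t_0$. By (R4), $G_t'$ has positive measure.

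By (R5), the points associated with almost every $x\in E_t$ lie in $E_t$ and have the same value of $U$ as $x$. Local biholomorphisms preserve null sets, so these points lie in $G_t$ for almost every $x$. Thus $G_t\cap U^{-1}(U(x))$ is infinite for almost every $x\in E_t$.

On the other hand, the area formula and Lemma \ref{closed} give
\[
\int_{\R^{2n}}\#\big(G_t\cap U^{-1}(c)\big)\,dc<\infty .
\]
So the values $c$ with an infinite fibre form a null set. By the area formula again, the preimage of this set in $G'_t$ is null. This is a contradiction.
\end{proof}

Minimality has not been used so far. It enters only in the next proposition.

\begin{proposition}\label{middle}
If $K_0$ is minimal and has no natural boundary of positive length, then $\mu=0$ or $\mu=2n$.
\end{proposition}

\begin{proof}
Suppose that $0<\mu<2n$. By Proposition \ref{complex}, $\mu=2(n-d)$ for an integer $d$ with $0<d<n$.

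\emph{The level sets are algebraic.} For almost every $c\in\R^\mu$, the set $M_{t,c}=G'_t\cap U^{-1}(c)$ is countably $2d$-rectifiable, and is oriented by $\Theta_t$. Let $S_{t,c}$ be the current of integration on it. The coarea formula gives
\begin{equation}\label{coarea}
\chi(U)\Theta_t=\int\chi(c)\,S_{t,c}\,dc,\qquad \int\operatorname{vol}_\omega(M_{t,c})\,dc\le C,
\end{equation}
with $C$ independent of $t$, by Lemma \ref{closed}. The left side of the first formula is closed for every $\chi$. Testing against a countable dense set of forms shows that $S_{t,c}$ is closed on $X_t$ for almost every $c$.

At almost every point of $G'_t$ the differentials $du_{a_1},\dots,du_{a_\mu}$ span $V$. So, for almost every $c$, the tangent planes of $M_{t,c}$ are the annihilators of $V$, which are complex by Proposition \ref{complex}. Hence $S_{t,c}$ has bidimension $(d,d)$. By (A7), its support $Z_{t,c}$ is an algebraic set of dimension $d$, or is empty. It agrees with $M_{t,c}$ up to a set of $2d$-dimensional measure zero, and its degree is proportional to $\operatorname{vol}_\omega(M_{t,c})$.

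\emph{The flow preserves them.} Take distinct points $t_j\to t_0$. By (\ref{coarea}) and Fatou's lemma, $\liminf_j\deg Z_{t_j,c}<\infty$ for almost every $c$. Let $C_0\subset\C$ be a countable algebraically closed field over which the model and the point $t_0$ are defined. Let $N\subset X_{t_0}$ be the union of the following sets:
\begin{itemize}
\item the proper subvarieties of $X_{t_0}$ defined over $C_0$;
\item for each $j$, the points of $G'_{t_0}$ which the holomorphic flow along the segment $[t_0,t_j]$ carries into $E_{t_j}\setminus G'_{t_j}$.
\end{itemize}
By (R4), $N$ is null. By the coarea formula, it meets almost every $M_{t_0,c}$ in a set of $2d$-dimensional measure zero.

Since $G'_{t_0}$ has positive measure, we can fix a value $c$ which has all these properties and for which $Z_{t_0,c}\ne\emptyset$. Take a smooth point $x_0\in Z_{t_0,c}\cap E_{t_0}$ outside $N$, and a small connected neighbourhood $Z'$ of $x_0$ in $Z_{t_0,c}$. For large $j$, the flow maps $Z'$ biholomorphically into $E_{t_j}$. It maps almost every point of $Z'$ into $M_{t_j,c}$, by (R4). Therefore $\varphi(Z',t_j)\subset Z_{t_j,c}$. After passing to a subsequence, these algebraic sets have degree at most some $D$. As $d<n$, for each large $j$ there is a polynomial of degree at most $D$ which vanishes on $\varphi(Z',t_j)$ but not on $X_{t_j}$.

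\emph{The contradiction.} Choose polynomials $P_1,\dots,P_l$ forming a basis of the functions of degree at most $D$ on the generic fibre of $\X\to T$. They form such a basis on all but finitely many fibres. Thus, for any $z_1,\dots,z_l\in Z'$, the determinant
\[
\det\big(P_p(\varphi(z_q,\zeta))\big)_{p,q}
\]
vanishes at $\zeta=t_j$ for all large $j$. It is holomorphic in $\zeta$, so it vanishes identically.

Let $F$ be the field of germs at $t_0$ of meromorphic functions of $\zeta$. Regard $y=\varphi|_{Z'\times D(t_0,\varepsilon)}$ as a solution in the field of meromorphic germs at $(x_0,t_0)$, with the derivation $\partial/\partial\zeta$. The vanishing of the determinants shows that $P_1(y),\dots,P_l(y)$ are linearly dependent over $F$. Hence $\trdeg(F\langle y\rangle|F)<n$. This transcendence degree is positive, since $y$ depends on the point of $Z'$.

Finally, $y$ is generic over $C_0(T)$. Indeed, a relation satisfied by $y$ can be divided by a power of $t-t_0$ so as to be nontrivial on $X_{t_0}$, and this would put $x_0$ in $N$. We have contradicted minimality.
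\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $K$ be minimal, and let $K_0$ be the finite quotient of Section \ref{quotient}. If $K_0$ has a natural boundary of positive length, then $K$ is of boundary type. Otherwise $\mu\in\{0,2n\}$, by Proposition \ref{middle}. If $\mu=0$, then $K$ is of Painlev\'e type, by Proposition \ref{zero}.

If $\mu=2n$, then $K_0$ has finitely many companions, by Proposition \ref{full}. So $\operatorname{Gal}(L|K_0)$ has finite index in the group $G$ of differential $k$-automorphisms of $L$. The fixed field $K_1=L^G$ is then a finite quotient of $K$. Every companion of $K_1$ extends to an element of $G$, and is therefore the identity. By minimality, two generic solutions of $K_1$ are either independent or algebraic over each other. In the second case they are equal. Thus $K$ is of rigid type.

For the last assertion, note that an equation of rigid type has finitely many companions, since they all restrict to the identity on a finite quotient.
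\end{proof}

\section{Algebraic relations among solutions}\label{applications}

\begin{proof}[Proof of Corollary \ref{sing}]
Let $K_0$ be any finite quotient of $K$. For almost every solution $y$ of $K$, the corresponding solution $y_0$ of $K_0$ is a rational function of $y$ over $k$, and $y$ is algebraic over $k(y_0)$. Thus $y$ has only poles and isolated algebraic branch points wherever $y_0$ is meromorphic.

Let $\tau$ be an exposed singularity of $y_0$. We can continue $y$ along a polygonal path which reaches the relevant disc of meromorphy of $y_0$ and then ends at $\tau$, avoiding these branch points. If $y$ has a Puiseux expansion at $\tau$, then so has $y_0$. By the Poincar\'e--Volterra theorem, $y_0$ has only countably many algebraic singularities. So the exposed singularities of $y_0$ lie in the union of $\operatorname{Sing}(y)$ and a countable set. Hence $K$ is not of boundary type, and Theorem \ref{main} gives the first assertion.

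If $K_0$ has the Painlev\'e property, the same remark shows that $\operatorname{Sing}(y)\subseteq\Sigma$ for almost all $y$. This gives the second assertion.
\end{proof}

\begin{proof}[Proof of Corollary \ref{lascar}]
By Theorem \ref{main}, there is a finite quotient $K_1$ whose distinct generic solutions are pairwise independent. Geometric triviality passes to $K_1$, so they are jointly independent. Each generic solution of $K_1$ has finitely many lifts to $K$. Hence there are only finitely many types of $m$-tuples of generic solutions of $K$, for each $m$.
\end{proof}

\begin{remark}
Corollary \ref{sing} applies to every minimal equation with the quasi-Painlev\'e property, that is, with only algebraic movable singularities along paths of finite length. Second order families with this property are given by Shimomura \cite{Shi07} and by Filipuk and Halburd \cite{FH09}. In every order, a minimal equation with this property is of Painlev\'e or rigid type, exactly as in order one.
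\end{remark}

\end{document}
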